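\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dv}{\operatorname{div}}

\title{\bf The Limit of the Inverse Mean Curvature Flow on a Closed Hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every closed immersed $H>0$ hypersurface $N_0\subset\R^{n+1}$ with $2\le n\le 6$, we prove that $|A|$ stays bounded under Inverse Mean Curvature Flow for as long as the flow exists. The case $n=2$ settles a conjecture of Harvie. At a finite singular time the flow converges, with no rescaling and no subsequence, to a $C^{1,1}$ immersion. Both the dimension range and the regularity are optimal: for $n\ge7$ the hole of a round torus closes and $|A|$ blows up, and for $2\le n\le6$ there is an embedded sphere whose limit is not $C^2$.
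\end{abstract}

\section{Introduction}

Take a thin tube around a circle in $\R^{n+1}$ and push it outward with speed $1/H$. Its hole shrinks at a definite rate, so the motion breaks down in finite time. Whether the hole has closed by then turns out to depend on the dimension, and the same threshold governs all closed hypersurfaces. Throughout, $N$ is a closed connected $n$-manifold, $n\ge 2$, and $F:N\times[0,T)\to\R^{n+1}$ is a smooth family of immersions solving Inverse Mean Curvature Flow (IMCF),
\begin{equation}\label{IMCF}
\frac{\partial F}{\partial t}=\frac1H\,\nu,\qquad H>0 .
\end{equation}
We write $N_t=F_t(N)$, $H_0=\max_{N_0}H$, $A$ for the second fundamental form, and $T_{\max}$ for the maximal existence time.

Strictly star-shaped data flow forever, by Gerhardt \cite{Ger} and Urbas \cite{Urb}. In general, a solution with $T<\infty$ and $\inf H>0$ extends past $T$, by Smoczyk \cite{Smo} for $n=2$ and Huisken--Ilmanen \cite[Corollary 2.3]{HI2} for all $n$. The curvature estimate behind this criterion degenerates as $H\to0$, so it does not describe the singularity. Neither does the regularity theory for weak solutions \cite{HI1,Hei}, since a classical solution departs from the weak one once it ceases to be outward minimizing.

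Harvie \cite{Har} proved that for a rotationally symmetric embedded torus in $\R^3$, $|A|$ is bounded up to $T_{\max}$, and that a reparametrized subsequence converges in $C^1$ to an embedded torus. He conjectured that $|A|$ is bounded for every solution in $\R^3$ \cite[Conjecture 6.4]{Har}. We know of no further progress on this conjecture. We prove it in a quantitative form, with no assumption on symmetry, topology or embeddedness.

\begin{theorem}\label{main}
Let $2\le n\le6$. Every solution of \eqref{IMCF} satisfies
\begin{equation}\label{est}
\max_{N_t}|A|\le C\,H_0\,e^{-t/n}\big(1+t^{-1/2}\big),\qquad 0<t<T,
\end{equation}
where $C$ depends only on $n$ and an upper bound for $H_0^n|N_0|$. In particular, $\sup_{N\times[0,T_{\max})}|A|<\infty$.
\end{theorem}

\begin{theorem}\label{limit}
Let $2\le n\le 6$ and $T_{\max}<\infty$. There are diffeomorphisms $\alpha_t$ of $N$ such that, as $t\to T_{\max}$, the maps $F_t\circ\alpha_t$ converge in $C^{1,\beta}$ for every $\beta<1$ to a $C^{1,1}$ immersion. The maps $F_t$ themselves converge uniformly, and their induced metrics converge uniformly to a continuous Riemannian metric.
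\end{theorem}

We denote the limit by $N_{T_{\max}}$. The next two results show that neither the dimension range nor the class $C^{1,1}$ can be improved to $n\le7$ or to $C^2$.

\begin{theorem}\label{pinch}
Let $n\ge7$, and let $N_0$ be the boundary of the $\varrho$-neighborhood of the unit circle in $\R^2\times\{0\}\subset\R^{n+1}$, where $0<\varrho<\frac{n-1}{n}$ (the range in which $H>0$). Then $T_{\max}<\infty$ and each $N_t$ is embedded, while $\operatorname{dist}(0,N_t)\to0$ and $\max_{N_t}|A|\to\infty$ as $t\to T_{\max}$.
\end{theorem}

\begin{theorem}\label{notC2}
For each $2\le n\le6$ there is a smooth, embedded, rotationally symmetric $H>0$ sphere $N_0\subset\R^{n+1}$ such that $T_{\max}<\infty$ and $N_{T_{\max}}$ is an embedded hypersurface which is not $C^2$.
\end{theorem}

As in \cite{Har}, we rescale and use the upper bound on $H$ to produce a minimal hypersurface. There, symmetry identifies it as a catenoid, which Gauss--Bonnet excludes. Here we show instead that it is \emph{stable}: the flow has swept out a collar behind $N_t$, and its normal field nearly calibrates that collar.

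The paper is organized as follows. Section 2 describes the flow by local graphs and proves an interior estimate for them. Section 3 contains the stability inequality. We prove Theorem \ref{main} by rescaling in Section 4, and Theorem \ref{limit} in Section 5. Sections 6 and 7 treat the examples of Theorems \ref{pinch} and \ref{notC2}.

\section{Preserving Local Graphs}

Set $\Box=H^2\partial_t-\Delta$ and $\cP=\Box-|A|^2$. The standard evolution equations \cite{HI2} become
\begin{gather}
\Box F=2H\nu,\qquad \cP\nu=0,\qquad \cP\langle F,\nu\rangle=0,\qquad \cP H^{-1}=0,\label{evol}\\
\cP A^i_j=-2HA^i_kA^k_j-2H^{-1}\nabla^iH\nabla_jH.\label{evolA}
\end{gather}
The maximum principle and the first variation of area give the familiar facts
\begin{equation}\label{basic}
H\le H_0e^{-t/n},\qquad |N_t|=e^t|N_0|,\qquad |F|\le e^{t/n}\max|F_0| .
\end{equation}
Since the speed is positive, $F$ is a local diffeomorphism from spacetime to $\R^{n+1}$. We give spacetime the pulled-back flat metric. Its volume element is $H^{-1}d\mu\,dt$, and $\nu$ is a unit vector field on it with divergence $H$.

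There is no upper bound for the speed, so we must check that a graphical piece of $N_t$ cannot tilt abruptly. Fix $\eta=10^{-2}$. Call $N_t$ \emph{$R$-flat} if $|\nu(q)-\nu(q')|\le\eta$ whenever $q$ and $q'$ have intrinsic distance at most $4R$. If $|A|\le K$, this holds with $R=\eta/(4K)$.

\begin{lemma}[Sheets]\label{sheet}
Suppose $N_t$ is $R$-flat for all $t$ in an interval $J$. Fix $(p,t_0)\in N\times J$, and choose Euclidean coordinates $(y,z)\in\R^n\times\R$ with $F(p,t_0)=0$ and $\nu(p,t_0)=e_{n+1}$. There are a relatively closed interval $I\subset J$ containing $t_0$ and smooth maps $\varphi:\overline B_R\times I\to N$, $f:\overline B_R\times I\to\R$, with $\varphi(0,t_0)=p$, such that
\[
F(\varphi(y,t),t)=(y,f(y,t)),\qquad |Df|\le\tfrac1{10},\qquad \partial_tf=H^{-1}\sqrt{1+|Df|^2}.
\]
Moreover $|f(0,t)|\le\eta R$ on $I$, with equality at any endpoint of $I$ that is not an endpoint of $J$.
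\end{lemma}

We call the image of $(y,t)\mapsto(\varphi(y,t),t)$ the \emph{sheet through $(p,t_0)$}.

\begin{proof}
Requiring $F(q(t),t)$ to stay on the $z$-axis gives an ODE for $q(t)\in N$, which is smooth where $\langle\nu,e_{n+1}\rangle>0$. Let $I$ be the largest interval on which the solution with $q(t_0)=p$ exists and satisfies $|\nu-e_{n+1}|\le10\eta$ and $|z|\le\eta R$. It is relatively closed because $N$ is compact.

For $t\in I$ we have $|\nu-e_{n+1}|\le11\eta$ on the intrinsic $4R$-ball about $q(t)$. Hence a neighborhood of $q(t)$ is the graph of a function $f(\cdot,t)$ on $\overline B_R$, smooth in $t$, and $R$-flatness gives $|Df(y,t)-Df(0,t)|\le2\eta$. The formula for $\partial_tf$ is \eqref{IMCF}. It shows that $d=\pm(f(\cdot,t)-f(\cdot,t_0))$ is nonnegative for one choice of sign. Thus for $|y|=R$,
\[
0\le d(y)\le d(0)+\langle Dd(0),y\rangle+4\eta R .
\]
Since $d(0)\le\eta R$, we get $|Df(0,t)|=|Dd(0)|\le5\eta$. So the constraint on $\nu$ is never attained, and $|Df|\le7\eta$.
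\end{proof}

On a sheet we can estimate $|A|$ with no lower bound on $H$. Interior estimates of this kind go back to Heidusch \cite{Hei}, and the test function below is modeled on that of Ecker--Huisken \cite{EH}.

\begin{lemma}[Interior Estimate]\label{interior}
If $N_t$ is $R$-flat and $H\le h$ for $t\in[t_0-\tau,t_0]$, then
\[
\max_{N_{t_0}}|A|\le C_n\big(R^{-1}+h+h\tau^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Work in the sheet through $(p,t_0)$, with $J=[t_0-\tau,t_0]$. Let $\lambda$ be the largest principal curvature, so that $0<\lambda\le|A|\le2n\lambda$. Put
\[
\rho=\tfrac12\eta R,\qquad \chi=\rho^2-|F|^2,\qquad \theta=t-t_0+\tau,\qquad v=\langle\nu,e_{n+1}\rangle-\tfrac12\in[\tfrac25,\tfrac12].
\]
By \eqref{evol}, $\Box v\ge2|A|^2v$, and $\Box\chi\le2n+4h\rho$ where $\chi\ge0$. Also $|\nabla v|\le|A|$, and $|\nabla\chi|\le2\rho$ there.

Consider $G=\chi\sqrt\theta\,\lambda/v$ on the compact part of the sheet where $\chi\ge0$. At the first time in $I$, either $\theta=0$, or $f(0,t)=-\eta R$ and the graph misses $\{\chi\ge0\}$. So $G$ attains its positive maximum away from the parabolic boundary. Near that point replace $\lambda$ by $A(\xi,\xi)/g(\xi,\xi)$, where $\xi$ is a top eigenvector, extended by radial parallel transport and constant in time. Then \eqref{evolA} gives $\Box\lambda\le|A|^2\lambda$ at the point. Using $\nabla\log\lambda=\nabla\log v-\nabla\log\chi$, we find
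\begin{align*}
0\le\Box\log G&\le-|A|^2+|\nabla\log\lambda|^2-|\nabla\log v|^2+|\nabla\log\chi|^2+\frac{\Box\chi}{\chi}+\frac{h^2}{2\theta}\\
&\le-|A|^2+\frac{10\rho|A|}{\chi}+\frac{8\rho^2}{\chi^2}+\frac{2n+4h\rho}{\chi}+\frac{h^2}{2\theta}.
\end{align*}
Therefore $\max G^2\le C_n(\tau\rho^2+\tau h\rho^3+h^2\rho^4)$. Since $G(p,t_0)=2\rho^2\sqrt\tau\,\lambda(p,t_0)$, the lemma follows.
\end{proof}

\section{A Stability Estimate on the Curvature}

If $H\le h$, then in time $\tau$ the flow advances by at least $\tau/h$ everywhere. An inward variation of size $\sigma$ changes area by about $h\sigma$ to first order and by about $\sigma^2$ to second order. When $h\ll\sigma\le\tau/h$, the variation stays in the swept region and the second order term dominates. The comparison we use is the calibration argument that underlies \cite{HI1}.

\begin{proposition}[Almost Stability]\label{stable}
There are $\epsilon_n,C_n>0$ with the following property. Suppose a solution on $[t_0-\tau,t_0]$, $0<\tau\le1$, satisfies $|A|\le2$ and $H\le\epsilon\sqrt\tau$ with $\epsilon\le\epsilon_n$. Then for every $C^1$ function $\phi$ on $N_{t_0}$ with $0\le\phi\le1$ and $|\nabla\phi|\le1$,
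\[
\int_{N_{t_0}}|A|^2\phi^2\,d\mu\le\int_{N_{t_0}}|\nabla\phi|^2\,d\mu+C_n\sqrt\epsilon\,\big|\{\phi>0\}\big| .
\]
\end{proposition}

\begin{proof}
Let $h=\epsilon\sqrt\tau$, $\sigma=\sqrt{\epsilon\tau}$ and $R=\eta/8$. Every slice is $R$-flat, and $\sigma\le\min\{\eta R,\tau/h\}$ if $\epsilon_n$ is small. In the sheet through any $(q,t_0)$ we have $\partial_tf\ge1/h$, so by Lemma \ref{sheet} the range of $f(0,\cdot)$ contains $[-\sigma,0]$. In other words, the segment
\[
\Phi(q,s)=F(q,t_0)-s\nu(q,t_0),\qquad0\le s\le\sigma,
\]
lifts through $F$ to a curve $\Psi(q,\cdot)$ in $N\times[t_0-\tau,t_0]$ starting at $(q,t_0)$. These lifts are geodesics of the flat metric, so $\Psi$ is smooth.

For small $\epsilon_n$, the map $\Phi$ is a local diffeomorphism with Jacobian $\det(I-sA)\le2$. Give $N\times[0,\sigma]$ the flat metric pulled back by $\Phi$. Then $\Psi$ is a local isometry, so $\Psi^*\nu$ is a unit vector field with divergence at most $h$, and it is the outward normal along $s=0$. The divergence theorem on $\{0\le s\le\sigma\phi(q)\}$ gives
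\[
|N_{t_0}|\le\int_{N_{t_0}}\mathcal J\,d\mu+2h\sigma\int_{N_{t_0}}\phi\,d\mu ,
\]
where $\mathcal J$ is the area element of the graph $s=\sigma\phi$. We have $\mathcal J=1$ where $\phi=0$. Elsewhere,
\begin{align*}
\mathcal J&=\det(I-\sigma\phi A)\sqrt{1+\sigma^2|(I-\sigma\phi A)^{-1}\nabla\phi|^2}\\
&\le1-\sigma H\phi+\tfrac12\sigma^2\big(|\nabla\phi|^2+(H^2-|A|^2)\phi^2\big)+C_n\sigma^3 .
\end{align*}
Discard $-\sigma H\phi\le 0$ and divide by $\sigma^2/2$. The error is at most $C_n(h/\sigma+h^2+\sigma)|\{\phi>0\}|$, and each term in parentheses is at most $\sqrt\epsilon$.
\end{proof}

\section{Rescaling at a Curvature Maximum}

The dimension enters only through the following theorem, due to Schoen--Simon--Yau \cite{SSY} for $n\le5$ and to Bellettini \cite[Theorem 1]{Bel} for $n=6$.

\begin{theorem}\label{bern}
Let $2\le n\le6$. A complete, connected, two-sided stable minimal immersed hypersurface in $\R^{n+1}$, whose area in each ambient ball $B_r$ is at most $\Lambda r^n$, is a hyperplane.
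\end{theorem}

The area hypothesis holds along the flow. With $h=H_0e^{-t/n}$, the monotonicity formula \cite[\S17]{Sim} says that $e^{hr}r^{-n}|N_t\cap B_r(x)|$ is nondecreasing in $r$, where area is counted with multiplicity. Since $h^n|N_t|=H_0^n|N_0|$, treating $r\le1/h$ and $r\ge1/h$ separately gives
\begin{equation}\label{ratio}
|N_t\cap B_r(x)|\le\Lambda r^n\quad\text{for all }x,r,t,\qquad\Lambda=e\,H_0^n|N_0| .
\end{equation}

\begin{lemma}\label{flat}
Let $2\le n\le6$ and $\Lambda,R>0$. There is $\epsilon=\epsilon(n,\Lambda,R)\in(0,\epsilon_n]$ such that, if the hypotheses of Proposition \ref{stable} hold with this $\epsilon$ and $N_{t_0}$ has area ratios at most $\Lambda$, then $N_{t_0}$ is $R$-flat.
\end{lemma}

\begin{proof}
Otherwise there are solutions with $\epsilon_k\to0$ whose final slices $M_k$ fail to be $R$-flat at points $p_k$. Translate $p_k$ to the origin. Since $|A|\le2$, the $M_k$ are covered by graphs of uniform size with uniform $C^2$ bounds. By the pointed form of Langer's compactness argument \cite{Lan,Bre}, a subsequence converges locally in $C^1$ to a complete connected immersed hypersurface $\Sigma$, and the local graph functions converge weakly$^*$ in $W^{2,\infty}$. The normals converge, so $\Sigma$ is two-sided. As $H\to0$ uniformly, $\Sigma$ is minimal and hence smooth. It inherits the area bound.

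Let $\phi\in C_c^\infty(\Sigma)$ be nonnegative, and multiply it by a constant so that $\phi,|\nabla\phi|\le\frac12$. Transplant it to $M_k$ and apply Proposition \ref{stable}. The left side is lower semicontinuous under the weak convergence of second derivatives, so $\int_\Sigma|A|^2\phi^2\le\int_\Sigma|\nabla\phi|^2$. Nonnegative test functions suffice, so $\Sigma$ is stable, and by Theorem \ref{bern} it is a hyperplane. Thus the oscillation of $\nu$ on the intrinsic $4R$-ball about $p_k$ tends to zero, a contradiction.
\end{proof}

The convergence above is too weak to preserve the value of $|A|$ at a point. Lemma \ref{interior} makes up for this.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $t_1<T$ with $0<t_1\le1$, and let $(p,t_*)$ maximize $\sqrt t\,|A|$ on $N\times[0,t_1]$. Put
\[
Q=|A|(p,t_*),\qquad M=\sqrt{t_*}\,Q/H_0,\qquad\tau=t_*/4 .
\]
The dilation $QF$ solves \eqref{IMCF} with the same time variable and satisfies \eqref{ratio}. On $[t_*/4,t_*]$ it has $|A|\le2$ and $H\le2\sqrt\tau/M$, and it has $|A|=1$ at $(p,t_*)$.

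Let $R=2C_n$, with $C_n$ from Lemma \ref{interior}, and let $\epsilon=\epsilon(n,\Lambda,R)$. Suppose $M\ge2/\epsilon$. By Lemma \ref{flat}, the dilated slices are $R$-flat for all $t\in[t_*/2,t_*]$. Lemma \ref{interior} then gives $1\le C_n(R^{-1}+4/M)$, that is, $M\le8C_n$. In either case $M\le\max\{2/\epsilon,8C_n\}$, which proves \eqref{est} for $t\le1$.

For $t>1$, apply the same argument to the flow starting at time $t-1$, for which $H\le H_0e^{-(t-1)/n}$ and \eqref{ratio} still holds. Finally, $|A|$ is bounded near $t=0$ by smoothness.
\end{proof}

\begin{remark}
The area bound serves only to invoke Theorem \ref{bern}. That theorem holds without an area hypothesis for $n=2$ \cite{dCP,FCS,Pog}, $n=3$ \cite{CL}, $n=4$ \cite{CLMS}, $n=5$ \cite{Maz} and, by a recent preprint, $n=6$ \cite{HLW}. With these results the same proof gives \eqref{est} with $C=C(n)$. We do not use this below.
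\end{remark}

\section{The Limit at $T_{\max}$}

A curvature bound yields convergent subsequences, as in \cite{Har}. To get a single limit we must show that the flow travels only a short distance near the final time, even though its speed is unbounded. The following proposition holds in all dimensions. Together with Theorem \ref{main} it proves Theorem \ref{limit}.

\begin{proposition}\label{conv}
Suppose $T<\infty$ and $|A|\le K$ on $N\times[0,T)$. There are $t_1<T$, diffeomorphisms $\alpha_t$ of $N$, and functions $u(\cdot,t)$ increasing in $t$, such that
\begin{equation}\label{graph}
F_t\circ\alpha_t=F_{t_1}+u(\cdot,t)\,\nu_{t_1},\qquad t_1\le t<T .
\end{equation}
As $t\to T$ these maps converge in $C^{1,\beta}$, for all $\beta<1$, to a $C^{1,1}$ immersion. Also, $F_t$ and the induced metrics $g_t$ converge uniformly, and the limit metric is positive definite.
\end{proposition}

\begin{proof}
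The first variation of enclosed volume reads
\[
\frac{d}{dt}\int_{N_t}\langle F,\nu\rangle\,d\mu=(n+1)\int_{N_t}H^{-1}d\mu .
\]
By \eqref{basic}, spacetime therefore has finite volume, and the volume $\mathcal V(t_0)$ of $N\times[t_0,T)$ tends to $0$ as $t_0\to T$.

Let $R=\eta/(4K)$, and consider the sheet through $(p,t_0)$ with $J=[t_0,T)$. The function $d=f(\cdot,t)-f(\cdot,t_0)$ is nonnegative and $1$-Lipschitz, with $d(0)\le R$. Since the sheet is embedded in spacetime,
\[
c_n\,d(0)^{n+1}\le\int_{B_R}d\,dy\le\mathcal V(t_0).
\]
Thus $f(0,t)\le\delta(t_0):=(\mathcal V(t_0)/c_n)^{1/(n+1)}$. Choose $t_1$ with $\delta(t_1)<\eta R$. For $t_0\ge t_1$, Lemma \ref{sheet} shows that every such sheet persists on all of $[t_0,T)$.

Using the sheet through $(q,t_1)$, define $u(q,t)=f(0,t)$ and $\alpha_t(q)=\varphi(0,t)$. These depend smoothly on $(q,t)$ and satisfy \eqref{graph}. As $0\le u<1/(2K)$, the right side of \eqref{graph} is an immersion. Hence $\alpha_t$ is a local diffeomorphism homotopic to the identity, and so a diffeomorphism. The normal of the graph is parallel to $\nu_{t_1}-(I+uA_{t_1})^{-1}\nabla u$, so the slope bound in Lemma \ref{sheet} bounds $\nabla u$. The bound $|A|\le K$ and the smoothness of $N_{t_1}$ then bound $\nabla^2u$, independently of $t$. Since $u$ is increasing in $t$, it converges in $C^{1,\beta}$ to a $C^{1,1}$ function, which is at most $1/(2K)$ and so defines an immersion.

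For $t_0\ge t_1$, follow the trajectory $t\mapsto F(p,t)$ in the sheet through $(p,t_0)$. Its direction is $\nu$, so $|y|\le z/10$ along it, while $z\le\delta(t_0)+|y|/10$. It therefore stays in the sheet, and its length satisfies
\[
\int_{t_0}^T\frac{dt}{H(p,t)}\le2\delta(t_0).
\]
The remaining claims follow from $|\partial_tF|=1/H$ and $|\partial_tg|_g\le2K/H$.
\end{proof}

In particular, the embedded limit torus of \cite{Har} is $C^{1,1}$ and does not depend on the subsequence.

\section{Pinching in Higher Dimensions}

We now prove Theorem \ref{pinch}. Write $\R^{n+1}=\R^2\times\R^{n-1}$, let $r$ and $s$ be the norms of the two components, and put $m=n-2\ge5$. The plan is to trap $N_t$ inside the minimal cone $s^2=mr^2$, and then to show that $H$ cannot degenerate on a compact subset of the interior of this cone.

By uniqueness the flow is $O(2)\times O(n-1)$-invariant. It is generated by curves $\gamma_t(\xi)=(r,s)$, $0\le\xi\le\pi$, with $\gamma_0=(1-\varrho\cos\xi,\varrho\sin\xi)$. Since $F_t$ is an immersion, $r>0$ everywhere and $s>0$ except at the endpoints. Write $\nu=(\nu_r,\nu_s)$, let $\mathbf t=(\nu_s,-\nu_r)$ be the unit tangent and $\kappa$ the curvature of $\gamma_t$, and let $w=\langle F,\nu\rangle$. With primes denoting arc length derivatives,
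\begin{equation}\label{Hsym}
H=\kappa+\frac{\nu_r}{r}+m\frac{\nu_s}{s},\qquad w=r\nu_r+s\nu_s,\qquad w'=\kappa\langle\gamma,\mathbf t\rangle .
\end{equation}

For a unit vector $e\in\{0\}\times\R^{n-1}$, the function $\langle\nu,e\rangle$ solves the linear equation in \eqref{evol}. It is initially positive on an open half of $N$, and by reflection symmetry it vanishes on the boundary of that half. The strong maximum principle gives $\nu_s>0$ for $0<\xi<\pi$. So $\gamma_t$ is a graph over the $r$-axis and $N_t$ is embedded. The inner endpoint $(a(t),0)$ satisfies $\dot a=-1/H\le-1/H_0$, whence $T_{\max}<\infty$. One principal curvature there is $-1/a$. It remains to prove that $a(t)\to0$.

Our barrier is a polynomial of the type used to sub-calibrate minimal cones \cite{DP}. For $n=7$ it reflects the one-sided minimizing property found by Lin \cite{Lin}.

\begin{lemma}\label{cone}
On $N_t$ we have $G:=r^2(mr^2-s^2)\ge m\,a(t)^4$.
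\end{lemma}

\begin{proof}
At the inner endpoint, $H=(m+1)\kappa-1/a>0$ and $r=a+\frac12\kappa s^2+O(s^4)$. Hence
\[
G=ma^4+a^2(2ma\kappa-1)s^2+O(s^4)
\]
is initially strictly increasing along $\gamma_t$. Regard $s$ and $G$ as functions of $r$, and suppose $G$ has a first interior critical point. There $G>0$ and $G_{rr}\le0$. At this point write $s^2=(m-k)r^2$ with $0<k<m$. The equation $G_r=0$ gives
\[
ss_r=(m+k)r,\qquad s_r^2=\frac{(m+k)^2}{m-k},
\]
and $H>0$ reads $-ss_{rr}>(1+s_r^2)(ss_r/r-m)=k(1+s_r^2)$. Therefore
\[
\frac{G_{rr}}{2r^2}=m-3k-s_r^2-ss_{rr}>m-2k-(1-k)s_r^2=\frac{k\,[\,m(m-5)+(2m+1)k+k^2\,]}{m-k}.
\]
This is positive for $m\ge5$, a contradiction. So $G$ is increasing along $\gamma_t$.
\end{proof}

\begin{lemma}\label{mono}
Let $\zeta=Hw$. There is $\sigma>0$ such that $\max\{-\sigma,\min\{\zeta,\sigma\}\}$ is nondecreasing along $\gamma_t$ for every $t$.
\end{lemma}

\begin{proof}
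At $t=0$, $w=\varrho-\cos\xi$ has a single simple zero, so the claim holds for small $\sigma$. As a quotient of two solutions of $\cP\psi=0$, the function $\zeta$ satisfies $\Box\zeta=-2\langle\nabla\log H,\nabla\zeta\rangle$.

Take a smooth nondecreasing function $\Gamma$ whose derivative is positive exactly on $(-\sigma,\sigma)$. Given $\epsilon>0$, suppose that
\[
\Gamma(\zeta(\xi_2,t))-\Gamma(\zeta(\xi_1,t))+\epsilon(1+t),\qquad\xi_1\le\xi_2,
\]
vanishes for a first time. Then $t>0$ and $\xi_1<\xi_2$. As a function on $N$, $\Gamma(\zeta)$ has a local minimum over $\xi_2$ and a local maximum over $\xi_1$, even if these are endpoints. At each of the two points, either the derivative of $\Gamma$ vanishes or $\zeta$ has a local extremum of the same kind. So the time derivative of the displayed quantity is at least $\epsilon$, which is impossible. Now let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pinch}]
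Suppose $a(t)\ge a_0>0$ on $[0,T_{\max})$. By \eqref{basic} and Lemma \ref{cone}, there is $D$ with
\[
|F|\le D,\qquad r\ge a_0,\qquad mr^2-s^2\ge ma_0^4/D^2 .
\]
We claim that there are $w_0\in(0,a_0)$ and $c>0$, independent of $t$, such that
\begin{equation}\label{claim}
|w|\le w_0\ \text{ and }\ w'\ge0\quad\Longrightarrow\quad H\ge c .
\end{equation}
Substitute $\nu_r=(w-s\nu_s)/r$. First, $1\le|\nu_r|+\nu_s\le|w|/a_0+(1+\sqrt m)\nu_s$, so $\nu_s$ is bounded below when $|w|\le a_0/2$. Next,
\[
\langle\gamma,\mathbf t\rangle=\frac{(r^2+s^2)\nu_s-sw}{r},\qquad
\frac{\nu_r}{r}+m\frac{\nu_s}{s}=\frac{w}{r^2}+\frac{(mr^2-s^2)\nu_s}{r^2s}.
\]
Both are at least some $c>0$ once $w_0$ is small. By \eqref{Hsym}, $w'\ge0$ then forces $\kappa\ge0$ and $H\ge c$. This proves \eqref{claim}.

Note that $w\le-a_0$ at the inner endpoint and $w\ge a_0$ at the outer one. If $w(\xi)>0$, let $\bar w=\min\{w(\xi),w_0\}$, and let $\bar\xi\le\xi$ be the first point at which $w=\bar w$. There $w'\ge0$, so $\zeta(\bar\xi)\ge c\bar w$. Lemma \ref{mono} gives $\zeta(\xi)\ge\min\{c\bar w,\sigma\}$, and so
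\[
H(\xi)\ge\min\{c,\ cw_0/D,\ \sigma/D\}.
\]
If $w(\xi)<0$, the same bound follows by using the last point at which $w=-\min\{|w(\xi)|,w_0\}$. If $w(\xi)=0$, then $w'(\xi)\ge0$ by Lemma \ref{mono}, and \eqref{claim} applies directly.

Thus $\inf H>0$, and the flow extends past $T_{\max}$ by \cite[Corollary 2.3]{HI2}. This contradiction shows that the decreasing function $a(t)$ tends to $0$.
\end{proof}

\section{A Limit Which Is Not $C^2$}

The example for Theorem \ref{notC2} lies on the threshold between global existence and a neck singularity. A similar continuity argument produces degenerate neckpinches in Mean Curvature Flow \cite{AAG}. We first show that a $C^2$ limit cannot be singular if it is star-shaped near each piece of its minimal part.

\begin{proposition}[Continuation]\label{cont}
In the setting of Proposition \ref{conv}, suppose the limit $N_T$ is an embedded $C^2$ hypersurface, with normal $\nu_T$ and mean curvature $H_T\ge0$. Suppose $Z=\{H_T=0\}$ is a finite disjoint union of compact sets $Z_j$, and that there are points $o_j\in\R^{n+1}$ with $\langle P-o_j,\nu_T(P)\rangle>0$ for all $P\in Z_j$. Then the flow extends past $T$.
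\end{proposition}

\begin{proof}
By a partition of unity, choose a smooth vector field $Y$ with $\langle Y,\nu_T\rangle>0$ on $N_T$ and $Y(P)=P-o_j$ near $Z_j$. Let $U\supset Z$ be an open set on which $Y$ locally has this form. Choose $c,c_0>0$ so that
\[
\psi_0=\langle\nu,Y\rangle-c|F|^2
\]
exceeds $2c_0$ on $N_T$. By \eqref{evol}, $\cP\langle\nu,Y\rangle$ vanishes in $U$ and is bounded everywhere, because $|A|\le K$. Also $\cP(-|F|^2)\ge2n-4H|F|$. So there are $h,C_1>0$ such that $H_T\ge3h$ on $N_T\setminus U$ and, wherever $H\le h$,
\[
\cP\psi_0\ge cn\ \text{ in }U,\qquad\cP\psi_0\ge-C_1\ \text{ outside }U .
\]
Fix $M$ with $Mh^2/n\ge C_1+cn$.

Extend $\nu_T$ to a compactly supported $C^1$ field, and let $V$ be its mollification at scale $\delta$. As $\delta\to0$, $DV$ converges uniformly, $|D^2V|=o(\delta^{-1})$, and $|V-\nu_T|=O(\delta)$ on $N_T$. For $\Theta=\frac12|\nu-V|^2$, equation \eqref{evol} gives
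\begin{align*}
-\cP\Theta&=|\nabla(\nu-V)|^2-\langle\nu-V,|A|^2\nu-\Box V\rangle+|A|^2\Theta\\
&\ge\tfrac1n(H-\dv_{N_t}V)^2-C_2|\nu-V|(1+|D^2V|),
\end{align*}
with $C_2$ independent of $\delta$. Fix $\delta$ so small that, on $N_T$,
\[
MC_2|\nu-V|(1+|D^2V|)<cn,\qquad M\Theta<c_0,\qquad\dv_{N_T}V>2h\ \text{ outside }U .
\]
By $C^1$ convergence these inequalities, and $\psi_0>2c_0$, also hold on $N_t$ for $t$ in some interval $[t_2,T)$.

On this interval $\psi=\psi_0-M\Theta$ is bounded, exceeds $c_0$, and satisfies $\cP\psi>0$ wherever $H\le h$. At a new maximum of $H^{-1}/\psi$ we have
\[
0\le\Box(H^{-1}/\psi)=-H^{-1}\psi^{-2}\,\cP\psi,
\]
so $H>h$ there. Hence $H^{-1}$ is bounded, and \cite[Corollary 2.3]{HI2} applies.
\end{proof}

Now let $2\le n\le6$. For $\ell\ge1$, let $N_0^\ell\subset\R\times\R^n$ be the sphere obtained by revolving
\[
r=f_\ell(x)=\sqrt{1-x^2/\ell^2}\,\cosh x,\qquad|x|\le\ell,
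\]
about the $x$-axis. It is smooth, with positive curvature at the poles, because $f_\ell^2$ has simple zeros. Since
\[
(\log f_\ell)''=\frac1{\cosh^2x}-\frac{\ell^2+x^2}{(\ell^2-x^2)^2},
\]
we have $f_\ell f_\ell''-(f_\ell')^2=f_\ell^2(\log f_\ell)''<1$, and this implies $H>0$. As in Section 6, the profile remains a graph over the axis under the flow (see also \cite{HarRot}). So $N_t^\ell$ is embedded and bounds an increasing family of open sets $E_t^\ell$.

Say that a bounded open set $E$ has the \emph{hull property} if every compact minimal hypersurface with boundary in $E$ is contained in $\overline E$. Failure of this property persists under small $C^1$ perturbations of $\partial E$. If an embedded solution exists forever, then every $E_t$ has the hull property, as observed in \cite{HarRot}. Indeed, the sets $E_t$ exhaust $\R^{n+1}$, so an offending minimal hypersurface would touch some later $N_t$ from inside at an interior point, contradicting $H>0$.

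\begin{lemma}\label{thresh}
There is $\ell_*>1$ for which $T=T_{\max}(\ell_*)$ is finite and the limit $N_T$ is embedded and bounds a region with the hull property.
\end{lemma}

\begin{proof}
A connected solution which exists and is embedded for all time eventually becomes strictly star-shaped \cite{HarStar}. By continuous dependence on initial data and \cite{Ger,Urb}, the set $\{\ell:T_{\max}(\ell)=\infty\}$ is therefore relatively open in $[1,\infty)$. It contains $\ell=1$, since $f_1$ is even and log-concave, which makes $N^1_0$ strictly star-shaped.

It does not contain large $\ell$. To see this, take the catenoid with waist radius $L=\frac12f_\ell(\ell/2)$ at $x=0$, restricted to $|x|\le\ell/2$. Since $\ell/L\to0$, for large $\ell$ its boundary has radius less than $2L$ and so lies in $E_0^\ell$. Its waist lies outside $\overline{E_0^\ell}$, because $f_\ell(0)=1$.

Let $\ell_*=\inf\{\ell:T_{\max}(\ell)<\infty\}$. Then $\ell_*>1$ and $T=T_{\max}(\ell_*)<\infty$. Letting $\ell\nearrow\ell_*$ shows that $E_t^{\ell_*}$ has the hull property for each $t<T$. By Theorem \ref{main} and Proposition \ref{conv}, the profile of $N_T$ is a regular $C^1$ curve which meets the axis only at its ends and along which $x$ is nondecreasing. Such a curve is simple, so $N_T$ is embedded. The hull property passes to the $C^1$ limit.
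\end{proof}

\begin{proof}[Proof of Theorem \ref{notC2}]
Take $N_0=N_0^{\ell_*}$, let $E_T$ be the region bounded by $N_T$, and suppose $N_T$ is $C^2$. View $Z=\{H_T=0\}$ as a compact subset of the profile curve. For a point $o$ of the axis, put $w_o=\langle P-o,\nu_T\rangle$. We claim that each component $Z'$ of $Z$ admits an $o$ with $w_o>0$ on $Z'$.

Write $\nu_T=(\nu_x,\nu_r)$, with $\nu_r\ge0$, so that $w_o=(x-o)\nu_x+r\nu_r$. Where $\nu_x=0$ we have $w_o=r>0$. So if $\nu_x$ does not change sign on $Z'$, any sufficiently distant $o$ on the appropriate side works. This covers points and flat arcs.

Otherwise $Z'$ is a catenoid arc $r=f(x)$, $x_1\le x\le x_2$, with $f''>0$ and waist at some $x_0\in(x_1,x_2)$. We use Lindel\"of's classical tangent construction. For $x\neq x_0$, the tangent line at $x$ meets the axis at $o(x)=x-f/f'$, and
\[
\sqrt{1+f'^2}\;w_o=f'(x)\,(o-o(x)).
\]
The function $o(x)$ increases on each side of $x_0$, and $o(x)\to-\infty$ as $x\searrow x_0$. If $o(x_2)<o(x_1)$, any $o$ between these two values works.

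If not, decrease $x_2$ until $o(x_2)=o(x_1)=:o$. Dilate the catenoid piece over $[x_1,x_2]$ about $o$ by a factor slightly larger than $1$. Its waist leaves $\overline{E_T}$, because $w_o(x_0)>0$. Its endpoints slide along the tangent lines at $x_1$ and $x_2$. Since $N_T$ is $C^2$, its profile is a strictly convex graph near these two points, and so the displaced endpoints lie in $E_T$. This violates the hull property, and the claim is proved.

Each component of $Z$ now lies in the relative interior of a closed arc on which some $w_o$ is positive, and whose endpoints are poles or lie outside $Z$. Finitely many of these arcs cover $Z$. Their endpoints divide $Z$ into finitely many compact sets as in Proposition \ref{cont}. So the flow extends past $T_{\max}$, which is absurd. Hence $N_T$ is not $C^2$.
\end{proof}

Two questions remain open here. Our non-$C^2$ example is a sphere, and we do not know whether the limit of a rotationally symmetric torus in $\R^3$ is always smoother than $C^{1,1}$. For $n\ge7$, the proof of Theorem \ref{main} suggests that $|A|$ can blow up only on a set of dimension at most $n-7$, but we have not proved this.

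\end{document}
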